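\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Kos}{\textnormal{Kos}}
\newcommand{\Res}{\textnormal{Res}}
\newcommand{\Gal}{\textnormal{Gal}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Strong Multiplicity One and Sturm Bounds Independent of the Weight}
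\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a number field $F$, and fix a prime $p$ and a level away from $p$. We prove that one finite set of Hecke operators distinguishes all the systems of Hecke eigenvalues in the characteristic zero cohomology of $G$, in every weight and at every level at $p$. The same operators detect all congruences between these systems modulo powers of $p$. In particular, over any number field, a regular algebraic cuspidal representation of $GL_{n}$ of given conductor is determined by its components at a finite set of places that does not depend on the weight. The proof makes no use of Galois representations or $L$-functions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $F$ be a number field and let $\pi$ and $\pi^{\prime}$ be cuspidal automorphic representations of $GL_{n}(\A_{F})$. By the strong multiplicity one theorem \cite{JS}, they are isomorphic as soon as $\pi_{v}\cong\pi^{\prime}_{v}$ for almost all $v$. Now fix the conductor, and let $\pi$ and $\pi^{\prime}$ range over the regular algebraic representations of all weights. Langlands reciprocity predicts that it suffices to compare $\pi_{v}$ and $\pi^{\prime}_{v}$ on a single finite set of places, chosen once for the whole family. In this paper we prove this prediction for every $n$ and every $F$, together with its analogue for Hecke eigensystems on an arbitrary reductive group.

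Two approaches to the question have been available. The first uses analysis or geometry, and gives bounds that grow with the weight. For modular forms, the bound of Sturm \cite{Sturm} is linear in the weight. For $GL_{n}$, the theorems of Brumley \cite{Brumley} and Liu--Wang \cite{LW}, which improve on Moreno \cite{Moreno}, require all the places of norm up to a power of the analytic conductor. Even under the generalized Riemann hypothesis, this method only reaches a power of the logarithm of the analytic conductor (compare \cite{GH}). The dependence on the weight for modular forms is studied in \cite{Ghitza} and \cite{CG}.

The second approach is the method of Faltings and Serre \cite{Faltings}. Since there are only finitely many mod $p$ eigensystems of a given level, it gives a set of places independent of the weight, provided that Galois representations are known to exist. For $GL_{n}$ they have been constructed when $F$ is totally real or CM \cite{HLTT, Scholze}. Over other fields their existence is open, already for $n=2$. For a general group, Emerton conjectured that the big $p$-adic Hecke algebra is Noetherian \cite{EmertonICM}, and this would again produce a set of places independent of the weight. We prove this consequence of the conjecture unconditionally. We do not prove the conjecture itself.

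To state the result, let $G$ be a connected reductive group over $F$, fix a level $K^{p}$ away from $p$, and let $\HH$ be the product of the spherical Hecke algebras at the unramified places. Theorem \ref{thm:main} provides finitely many operators $t_{1},\dots,t_{m}\in\HH$ such that
\begin{equation}\label{eq:intro}
|\lambda(t)-\mu(t)|_{p}\leq\max_{1\leq j\leq m}|\lambda(t_{j})-\mu(t_{j})|_{p}\qquad\textnormal{for all }t\in\HH.
\end{equation}
Here $\lambda$ and $\mu$ are any two eigensystems in the characteristic zero cohomology of the locally symmetric spaces of tame level $K^{p}$. Their weights, their cohomological degrees and their levels at $p$ are arbitrary and need not agree. They may also come from overconvergent classes of finite slope, or from eigenvectors in completed cohomology. As far as we know, no such result was available without Galois representations. In contrast with the analytic bounds, our proof is not effective, and it applies only to cohomological forms.

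The argument takes place in the category of finitely generated modules over an Iwasawa algebra. The completed homology $M$ of \cite{EmertonInt, CEsurvey} is such a module for a compact open subgroup $K_{p}$ at $p$. This fact has been used to bound multiplicities of automorphic forms by Calegari--Emerton \cite{CEbounds}, Marshall \cite{Marshall} and Fu \cite{Fu}. Our observation is that one should apply it to the square $M\widehat{\otimes}M$, which is a Noetherian module over the Iwasawa algebra of $K_{p}\times K_{p}$. The sum of the images of the operators $t\otimes1-1\otimes t$ is then a finite sum, and this gives (\ref{eq:intro}) whenever $\lambda$ and $\mu$ are realized by linear functionals on $M$. A classical cohomology class need not define such a functional, since it may come from a higher Tor group of $M$. We show that its eigensystem is nevertheless realized by one, by applying the Artin--Rees lemma to a Koszul complex.

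\textit{The arrangement of the paper.} Section \ref{sec:prelim} contains the algebra, namely Theorem \ref{thm:abstract} and two lemmas on Koszul complexes. In Section \ref{sec:homology}, we describe completed homology by a complex on which the Hecke operators commute strictly. The inequality (\ref{eq:intro}) is proved in Section \ref{sec:properties}, and Section \ref{sec:GLn} treats $GL_{n}$. The last section gives applications to functoriality, reciprocity and Hecke fields, and explains what is still missing for Emerton's conjecture.

\textit{Notation and conventions.} Let $p$ be a prime, let $E\subseteq\overline{\Q}_{p}$ be a finite extension of $\Q_{p}$ and let $\OO$ be its ring of integers. Outside of Section \ref{sec:applications}, one may take $E=\Q_{p}$. Let $\CC_{p}$ be the completion of $\overline{\Q}_{p}$, with absolute value $|\cdot|_{p}$ and ring of integers $\OO_{\CC_{p}}$. We regard $\overline{\Q}$ as a subfield of both $\CC$ and $\overline{\Q}_{p}$. None of the finite sets constructed in Sections \ref{sec:properties} and \ref{sec:GLn} depends on these embeddings. Let $\A^{\infty}$ be the finite adeles of $F$, and let $\A^{\infty,p}$ be the finite adeles away from $p$. Let $G_{p}=G(F\otimes\Q_{p})$ and $G_{\infty}=G(F\otimes\R)$. Tensor products without a subscript are taken over $\Z$. A homomorphism $\lambda$ from a commutative ring to a field is said to occur in a module if it is the system of eigenvalues of a non-zero vector.

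\section{Preliminaries and Iwasawa Algebras}\label{sec:prelim}

In this section, we recall some properties of Iwasawa algebras, and then prove the algebraic statements on which the rest of the paper depends.

For a compact $p$-adic Lie group $H$, let $\Lambda(H)=\OO[[H]]$. We use the following standard facts, for which see \cite[V.2.2.4]{Lazard} and \cite[\S\S1--3]{ST}.
\begin{enumerate}
\item The ring $\Lambda(H)$ is left and right Noetherian.
\item A finitely generated $\Lambda(H)$-module has a canonical profinite topology. All submodules are closed, and all linear maps between such modules are continuous.
\item A profinite torsion-free $\OO$-module is isomorphic to a product of copies of $\OO$.
\item A continuous action of $H$ on an $E$-Banach space extends to an action of $\Lambda(H)$.
\end{enumerate}
For profinite $\OO$-modules $M$ and $M^{\prime}$, let $M\widehat{\otimes}M^{\prime}$ be the projective limit of the modules $M/U\otimes_{\OO}M^{\prime}/U^{\prime}$, where $U$ and $U^{\prime}$ range over the open submodules. This operation preserves surjections, and $\Lambda(H)\widehat{\otimes}\Lambda(H^{\prime})=\Lambda(H\times H^{\prime})$. Hence, if $M$ and $M^{\prime}$ are finitely generated over $\Lambda(H)$ and $\Lambda(H^{\prime})$, then $M\widehat{\otimes}M^{\prime}$ is finitely generated over $\Lambda(H\times H^{\prime})$.

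\begin{definition}\label{def:eigensystem}
A \emph{Hecke module} is a triple $(H,M,\HH)$, where $H$ is a compact $p$-adic Lie group, $M$ is a finitely generated right $\Lambda(H)$-module, and $\HH$ is a commutative ring acting on $M$ by $\Lambda(H)$-linear endomorphisms.

A \emph{coefficient ring} is a commutative $\OO$-algebra $A$ that is separated and complete for a topology defined by ideals. An \emph{$A$-valued eigensystem} of $M$ is a ring homomorphism $\lambda:\HH\to A$ for which there is a continuous $\OO$-linear map $\varphi:M\to A$ such that $\varphi(M)$ generates the unit ideal and
\[
\varphi(tx)=\lambda(t)\varphi(x)\qquad\textnormal{for all }t\in\HH\textnormal{ and }x\in M.
\]
\end{definition}

No finiteness condition is imposed on $\HH$.

\begin{theorem}\label{thm:abstract}
Let $(H_{i},M_{i},\HH_{i})$ be Hecke modules for $1\leq i\leq r$, and let $\FF$ be any subset of $\OO\otimes\HH_{1}\otimes\dots\otimes\HH_{r}$. Then there is a finite subset $\FF_{0}\subseteq\FF$ with the following property. Suppose $A$ is a coefficient ring and $\lambda_{i}$ is an $A$-valued eigensystem of $M_{i}$ for each $i$. Let
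\[
\lambda:\OO\otimes\HH_{1}\otimes\dots\otimes\HH_{r}\to A
\]
be the $\OO$-algebra homomorphism given by the product of the $\lambda_{i}$. Then $\lambda(\FF)$ and $\lambda(\FF_{0})$ generate the same ideal of $A$.
\end{theorem}
\begin{proof}
Let $N=M_{1}\widehat{\otimes}\cdots\widehat{\otimes}M_{r}$. It is finitely generated over the Noetherian ring $\Lambda(H_{1}\times\dots\times H_{r})$. By (2), each element of $\HH_{i}$ acts continuously on $M_{i}$, so each $f\in\FF$ defines an endomorphism of $N$ that is linear over this ring. Therefore $\sum_{f\in\FF}fN$ is a finitely generated submodule, and there are $f_{1},\dots,f_{m}\in\FF$ with
\begin{equation}\label{eq:finite_sum}
\sum_{f\in\FF}fN=f_{1}N+\dots+f_{m}N.
\end{equation}
Let $\FF_{0}=\{f_{1},\dots,f_{m}\}$.

Choose $\varphi_{i}:M_{i}\to A$ as in Definition \ref{def:eigensystem}. Modulo any open ideal of $A$, each $\varphi_{i}$ factors through a finite quotient of $M_{i}$. Since $A$ is complete, there is a continuous $\OO$-linear map $\Phi:N\to A$ with
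\[
\Phi(x_{1}\otimes\dots\otimes x_{r})=\varphi_{1}(x_{1})\cdots\varphi_{r}(x_{r}).
\]
Its image generates the unit ideal. The identity $\Phi(fx)=\lambda(f)\Phi(x)$ holds for pure tensors $x$, and hence for all $x\in N$ by continuity.

Suppose $f\in\FF$ and $x\in N$. By (\ref{eq:finite_sum}), we can write $fx=\sum_{j}f_{j}y_{j}$ with $y_{j}\in N$, and so
\[
\lambda(f)\Phi(x)=\sum_{j=1}^{m}\lambda(f_{j})\Phi(y_{j}).
\]
As the elements $\Phi(x)$ generate the unit ideal, $\lambda(f)$ lies in the ideal generated by $\lambda(\FF_{0})$.
\end{proof}

The next two lemmas will be used to produce eigensystems. Suppose $D$ is a complex with commuting endomorphisms $\underline{f}=(f_{1},\dots,f_{n})$, and let $\Kos(\underline{f};D)$ be the total Koszul complex. Thus $\Kos(f_{1};D)$ is the cone of $f_{1}$, and
\[
\Kos(\underline{f};D)=\Kos(f_{2},\dots,f_{n};\Kos(f_{1};D)).
\]
Each $f_{j}$ acts by zero on the homology of this complex. The double complex defining it has only $n+1$ columns, so there is a convergent spectral sequence
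\begin{equation}\label{eq:ss}
H_{a}(\Kos(\underline{f};H_{b}(D)))\Longrightarrow H_{a+b}(\Kos(\underline{f};D)).
\end{equation}

\begin{lemma}\label{lem:AR}
Suppose $R$ is a right Noetherian ring and $N$ is a finitely generated right $R$-module. Let $f_{1},\dots,f_{n}$ be commuting $R$-linear endomorphisms of $N$ with $N=\sum_{j}f_{j}N$. Then $\Kos(\underline{f};N)$ is acyclic.
\end{lemma}
\begin{proof}
This is the Artin--Rees argument for a centrally generated ideal. Let $P$ be a term of the Koszul complex, which is a finite direct sum of copies of $N$, and let $Z\subseteq P$ be the submodule of cycles. Let $R[y_{1},\dots,y_{n}]$ be the polynomial ring in central variables of degree one. It acts on the graded module $\bigoplus_{k\geq0}P$, with $y_{j}$ mapping the $k$-th summand to the $(k+1)$-st by $f_{j}$. Since $P=\sum_{j}f_{j}P$, this graded module is generated in degree zero, and so it is Noetherian by the Hilbert basis theorem. Its graded submodule $\bigoplus_{k\geq0}Z$ is therefore generated in degrees at most $k_{0}$, for some $k_{0}$. In degree $k_{0}+1$, this says that $Z=\sum_{j}f_{j}Z$. Each $f_{j}Z$ consists of boundaries, so every cycle is a boundary.
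\end{proof}

\begin{lemma}\label{lem:fd}
Let $L$ be a field and let $B$ be a commutative $L$-algebra. Suppose $D$ is a complex of $B$-modules whose total homology $H_{\star}(D)$ is finite dimensional over $L$, and suppose $\lambda:B\to L$ occurs in $H_{\star}(D)$. Then $\Kos(\underline{f};D)$ is not acyclic for any $f_{1},\dots,f_{n}\in\ker\lambda$.
\end{lemma}
\begin{proof}
In a finite dimensional $B$-module, $\lambda$ occurs if and only if it is a Jordan--H\"older factor. The total homology of $\Kos(f_{1};D)$ is finite dimensional and surjects onto the kernel of $f_{1}$ on $H_{\star}(D)$. This kernel contains the $\lambda$-eigenvectors, so $\lambda$ occurs in the homology of $\Kos(f_{1};D)$. By induction, it occurs in the homology of $\Kos(\underline{f};D)$.
\end{proof}

\section{Hecke Eigensystems in Completed Homology}\label{sec:homology}

Let $G$ be a connected reductive group over $F$. Fix a compact open subgroup $K^{p}\subseteq G(\A^{\infty,p})$. Let $\Sigma$ be a set of finite places prime to $p$, containing all but finitely many places, such that $K^{p}$ is the product of hyperspecial subgroups $K_{v}$ for $v\in\Sigma$ and a subgroup at the remaining places. The constructions of the first two subsections are standard (compare \cite{CEsurvey} and \cite[\S2.1]{Hansen}).

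\subsection{Homology groups}

Let $K_{\infty}^{\circ}$ be a maximal connected compact subgroup of $G_{\infty}$. Let $A_{\infty}$ be the identity component of the real points of the maximal $\Q$-split central torus of $\Res_{F/\Q}G$, and let $X=G_{\infty}/K_{\infty}^{\circ}A_{\infty}$. For a compact open subgroup $I\subseteq G_{p}$, let
\[
Y(I)=G(F)\backslash\left(X\times G(\A^{\infty})/K^{p}I\right).
\]
Let $S_{\star}(X)$ be the singular chain complex of $X$, and let $W$ be an algebraic representation of $\Res_{F/\Q}G$ on a finite dimensional $\Q$-vector space. Taking coinvariants for the diagonal action of $G(F)$, define
\begin{align*}
C&=\left(S_{\star}(X)\otimes\Z[G(\A^{\infty})/K^{p}]\right)_{G(F)}\textnormal{ and}\\
C(W)&=\left(S_{\star}(X)\otimes\Z[G(\A^{\infty})/K^{p}]\otimes W\right)_{G(F)}.
\end{align*}
The group $G_{p}$ acts on both complexes by right translation. Fix a torsion-free compact open subgroup $K_{p}\subseteq G_{p}$.

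\begin{lemma}\label{lem:finite_type}
The complex $C$ (resp. $C(W)$) consists of free modules over $\Z[K_{p}]$ (resp. $\Q[K_{p}]$), and it is homotopy equivalent to a bounded complex of free modules of finite rank.
\end{lemma}
\begin{proof}
For $g\in G(\A^{\infty})$, the arithmetic group $G(F)\cap gK^{p}K_{p}g^{-1}$ embeds in a conjugate of $K_{p}$. It is therefore torsion-free, and acts freely and properly discontinuously on $X$. Give $G(\A^{\infty})/K^{p}$ the discrete topology. It follows that
\[
G(F)\backslash\left(X\times G(\A^{\infty})/K^{p}\right)\to Y(K_{p})
\]
is a principal covering for the abstract group $K_{p}$. The complexes $C$ and $C(W)$ are the singular chains of the source, with coefficients in $\Z$ and in the pullback of the local system attached to $W$. By \cite{BS}, the space $Y(K_{p})$ has the homotopy type of a finite CW complex. The cellular chains of the corresponding covering of this CW complex give the required bounded complexes.
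\end{proof}

Let $\Lambda=\Lambda(K_{p})$, and define
\[
\widetilde{C}=C\otimes_{\Z[K_{p}]}\Lambda\qquad\textnormal{and}\qquad M=\bigoplus_{i}H_{i}(\widetilde{C}).
\]
By Lemma \ref{lem:finite_type}, $M$ is a finitely generated $\Lambda$-module. The same lemma and the exactness of projective limits of compact modules show that $H_{i}(\widetilde{C})=\varprojlim_{I}H_{i}(Y(I),\OO)$. Thus $M$ is the total completed homology of tame level $K^{p}$.

\subsection{Hecke action}

For $v\in\Sigma$, let $\HH_{v}=\Z[K_{v}\backslash G(F_{v})/K_{v}]$, which is a commutative ring. For a subset $\Sigma^{\prime}\subseteq\Sigma$, let $\HH_{\Sigma^{\prime}}$ be the restricted tensor product of the $\HH_{v}$ with $v\in\Sigma^{\prime}$, and let $\HH=\HH_{\Sigma}$. A double coset $\coprod_{i}g_{i}K_{v}$ acts on $\Z[G(\A^{\infty})/K^{p}]$ by
\[
[gK^{p}]\mapsto\sum_{i}[gg_{i}K^{p}].
\]
This commutes with the actions of $G(F)$ and $G_{p}$. Hence $\HH$ acts on the complexes $C$, $C(W)$ and $\widetilde{C}$ themselves, and not only up to homotopy. In particular, $(K_{p},M,\HH)$ is a Hecke module.

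Suppose $I\subseteq K_{p}$ is an open subgroup. Then $C(W)\otimes_{\Q[I]}\Q$ computes $H_{\star}(Y(I),W)$. The dual of this homology is $H^{\star}(Y(I),W^{\vee})$ with its usual Hecke action, so the same eigensystems occur in both. For a finite extension $L$ of $\Q_{p}$, the formula $\sigma\otimes[g]\otimes w\mapsto(\sigma\otimes[g])\otimes g_{p}^{-1}w$ defines an $\HH$-equivariant isomorphism
\begin{equation}\label{eq:local_system}
C(W)\otimes_{\Q[I]}L\cong C\otimes_{\Z[I]}(W\otimes_{\Q}L),
\end{equation}
where $I$ acts on $W\otimes_{\Q}L$ through $G_{p}$.

\subsection{Definition of $\XX(K^{p})$}

\begin{definition}
Let $\XX(K^{p})$ be the set of $\OO_{\CC_{p}}$-valued eigensystems of the Hecke module $M$. A homomorphism $\lambda:\HH\to\overline{\Q}$ is \emph{classical of weight $W$} if it occurs in $H_{\star}(Y(I),W)\otimes_{\Q}\overline{\Q}$ for some open subgroup $I\subseteq K_{p}$. It is \emph{classical} if this holds for some $W$.
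\end{definition}

Every complex algebraic representation of $\Res_{F/\Q}G$ is a direct summand of some $W\otimes_{\Q}\CC$, so all weights are allowed in this definition. The values of a classical eigensystem $\lambda$ generate a number field $\Q(\lambda)$, and its conjugates under $\Gal(\overline{\Q}/\Q)$ are again classical.

The continuous $E$-valued dual of $M$ is the completed cohomology with $p$ inverted \cite{CEsurvey}. Since $M$ is compact, a non-zero continuous functional $M\to\CC_{p}$ can be scaled so that it is integral and takes a unit value. Hence $\XX(K^{p})$ contains the eigensystem of every eigenvector in completed cohomology.

\section{Properties of $\XX(K^{p})$}\label{sec:properties}

In this section, we show that $\XX(K^{p})$ contains the classical and the overconvergent eigensystems, and that finitely many Hecke operators determine its elements.

\subsection{Classical and overconvergent eigensystems}

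\begin{proposition}\label{prop:occurs}
Let $L\subseteq\overline{\Q}_{p}$ be a finite extension of $E$, let $I\subseteq G_{p}$ be a compact open subgroup, and let $V$ be a continuous representation of $I$ on an $L$-Banach space. Let $D=C\otimes_{\Z[I]}V$. Suppose $u$ is an $L$-linear endomorphism of the complex $D$ that commutes with $\HH$, and has finite dimensional kernel and cokernel on $H_{\star}(D)$. If $\lambda:\HH\to L$ occurs in this kernel, then $\lambda\in\XX(K^{p})$.
\end{proposition}
\begin{proof}
Let $\mathfrak{m}$ be the kernel of $\lambda:L\otimes\HH\to L$. Let $R=\Lambda\otimes_{\OO}L$, which is a Noetherian ring, and let $M_{L}=M\otimes_{\OO}L$. We first show that $\mathfrak{m}M_{L}\neq M_{L}$.

Assume the contrary. Since $M_{L}$ is finitely generated over $R$, there are $f_{1},\dots,f_{n}\in\mathfrak{m}$ with $M_{L}=\sum_{j}f_{j}M_{L}$. The same equality holds for each summand $H_{i}(\widetilde{C})\otimes_{\OO}L$. By Lemma \ref{lem:AR} and the spectral sequence (\ref{eq:ss}), the complex $\Kos(\underline{f};\widetilde{C}\otimes_{\OO}L)$ is acyclic. It consists of free $R$-modules and vanishes in negative degrees, so it is contractible. Therefore
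\begin{equation}\label{eq:acyclic}
\Kos(\underline{f};C\otimes_{\Z[K_{p}]}V^{\prime})=\Kos(\underline{f};\widetilde{C}\otimes_{\OO}L)\otimes_{R}V^{\prime}
\end{equation}
is acyclic for every left $R$-module $V^{\prime}$.

Let $J=I\cap K_{p}$ and take $V^{\prime}=\Z[K_{p}]\otimes_{\Z[J]}V$. This is a Banach representation of $K_{p}$ over $L$, hence an $R$-module, and $C\otimes_{\Z[K_{p}]}V^{\prime}=C\otimes_{\Z[J]}V$. The projection from this complex to $D$ has the $\HH$-equivariant section
\[
c\otimes x\mapsto\frac{1}{[I:J]}\sum_{g\in I/J}cg\otimes g^{-1}x.
\]
So $\Kos(\underline{f};D)$ is a direct summand of (\ref{eq:acyclic}) and is acyclic. Let $D^{\prime}$ be the cone of $u$. Then $\Kos(\underline{f};D^{\prime})$ is the cone of $u$ on $\Kos(\underline{f};D)$, and it is acyclic as well. On the other hand, $H_{\star}(D^{\prime})$ is finite dimensional and surjects onto the kernel of $u$ on $H_{\star}(D)$, so $\lambda$ occurs in it. This contradicts Lemma \ref{lem:fd}.

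Let $\OO_{L}$ be the ring of integers of $L$, and let $Q$ be the image of $M\otimes_{\OO}\OO_{L}$ in $M_{L}/\mathfrak{m}M_{L}$. We have shown that $Q\neq0$. It is finitely generated over $\OO_{L}[[K_{p}]]$ and has no $p$-torsion. By facts (2) and (3) of Section \ref{sec:prelim}, applied over $\OO_{L}$, there is a continuous $\OO_{L}$-linear surjection $Q\to\OO_{L}$. Let $\varphi$ be the composition $M\to Q\to\OO_{L}$. It is continuous, its image generates the unit ideal, and its $L$-linear extension to $M_{L}$ kills $\mathfrak{m}M_{L}$. Hence $\varphi(tx)=\lambda(t)\varphi(x)$ for all $t\in\HH$ and $x\in M$. Choosing $x$ with $\varphi(x)$ a unit shows that $\lambda(\HH)\subseteq\OO_{L}$, and so $\lambda\in\XX(K^{p})$.
\end{proof}

\begin{corollary}\label{cor:classical}
Every classical eigensystem belongs to $\XX(K^{p})$.
\end{corollary}
\begin{proof}
Choose $L$ containing the values of the eigensystem. By (\ref{eq:local_system}), we can apply Proposition \ref{prop:occurs} with $V=W\otimes_{\Q}L$ and $u=0$. The homology is finite dimensional by Lemma \ref{lem:finite_type}.
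\end{proof}

\begin{remark}\label{rmk:overconvergent}
Suppose $G$ is split at the places above $p$. Let $I$ be an Iwahori subgroup, and let $V$ be the Banach module of analytic functions of a $p$-adic weight over $L$, as in \cite[\S2.2]{Hansen}. The operator $U$ attached to a strictly dominant element of the torus acts on $D$ and commutes with $\HH$. On a finite complex of Banach spaces homotopy equivalent to $D$, it is represented by compact operators \cite[\S3.1]{Hansen}. Hence $u=U-\alpha$ satisfies the hypothesis of Proposition \ref{prop:occurs} for every $\alpha\in L^{\times}$. It follows that $\XX(K^{p})$ contains every eigensystem in finite slope overconvergent homology.
\end{remark}

\subsection{Finite determination}

\begin{theorem}\label{thm:main}
Let $\Sigma^{\prime}$ be any subset of $\Sigma$. There are finitely many elements $t_{1},\dots,t_{m}\in\HH_{\Sigma^{\prime}}$, depending only on $G$, $K^{p}$, $p$ and $\Sigma^{\prime}$, such that
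\[
|\lambda(t)-\mu(t)|_{p}\leq\max_{1\leq j\leq m}|\lambda(t_{j})-\mu(t_{j})|_{p}
\]
for all $\lambda,\mu\in\XX(K^{p})$ and all $t\in\HH_{\Sigma^{\prime}}$. In particular, suppose $\lambda$ and $\mu$ are classical, of any weights and any levels at $p$. If they agree on $t_{1},\dots,t_{m}$, then they agree on $\HH_{\Sigma^{\prime}}$. If they are congruent on $t_{1},\dots,t_{m}$ modulo an ideal of $\OO_{\CC_{p}}$, then they are congruent on $\HH_{\Sigma^{\prime}}$ modulo the same ideal.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:abstract} to two copies of $(K_{p},M,\HH)$, with $A=\OO_{\CC_{p}}$ and
\[
\FF=\left\{t\otimes1-1\otimes t:\,t\in\HH_{\Sigma^{\prime}}\right\}.
\]
We obtain $t_{1},\dots,t_{m}$ such that $\lambda(t)-\mu(t)$ always lies in the ideal generated by the elements $\lambda(t_{j})-\mu(t_{j})$. This is the stated inequality. The assertions about classical eigensystems follow from Corollary \ref{cor:classical}.
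\end{proof}

The elements $t_{j}$ involve only finitely many places, so they lie in $\HH_{S}$ for a finite set $S\subseteq\Sigma^{\prime}$.

\section{Cuspidal Representations of $GL_{n}$}\label{sec:GLn}

In this section, we translate Theorem \ref{thm:main} into a statement about automorphic representations, and give some examples. Recall that a cuspidal automorphic representation $\pi$ of $GL_{n}(\A_{F})$ is regular algebraic if $\pi_{\infty}$ has the infinitesimal character of an irreducible algebraic representation of $\Res_{F/\Q}GL_{n}$.

\begin{theorem}\label{thm:GLn}
Let $F$ be any number field, let $n\geq1$, let $\mathfrak{n}$ be a non-zero ideal of the ring of integers of $F$, and let $p$ be a prime. There is a finite set $S$ of finite places not dividing $\mathfrak{n}p$ with the following property. Suppose $\pi$ and $\pi^{\prime}$ are regular algebraic cuspidal automorphic representations of $GL_{n}(\A_{F})$ whose conductors divide $\mathfrak{n}p^{a}$ for some $a\geq0$. If $\pi_{v}\cong\pi^{\prime}_{v}$ for all $v\in S$, then $\pi\cong\pi^{\prime}$. Moreover, $S$ can be chosen to be disjoint from any given finite set of places.
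\end{theorem}
\begin{proof}
Let $K^{p}$ be the group of integral invertible matrices away from $p$ whose last row is congruent to $(0,\dots,0,1)$ modulo $\mathfrak{n}$. Let $\Sigma$ be the set of finite places prime to $\mathfrak{n}p$, and let $\Sigma^{\prime}$ be the complement in $\Sigma$ of the given finite set. Choose $t_{1},\dots,t_{m}$ as in Theorem \ref{thm:main}, and a finite set $S\subseteq\Sigma^{\prime}$ such that they all lie in $\HH_{S}$.

By the assumption on the conductor, the finite part of $\pi$ has a non-zero vector fixed by $K^{p}I$, for some open subgroup $I\subseteq K_{p}$. The ring $\HH$ acts on such vectors through a character $\lambda_{\pi}$. For $v\in\Sigma$, the restriction of $\lambda_{\pi}$ to $\HH_{v}$ and the isomorphism class of $\pi_{v}$ determine each other. A regular algebraic cuspidal representation contributes to cuspidal cohomology with coefficients in an algebraic representation, and cuspidal cohomology injects into the cohomology of $Y(I)$ \cite[\S3.5]{Clozel}. Therefore $\lambda_{\pi}$ is classical, and so is $\lambda_{\pi^{\prime}}$.

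If $\pi_{v}\cong\pi^{\prime}_{v}$ for $v\in S$, then $\lambda_{\pi}(t_{j})=\lambda_{\pi^{\prime}}(t_{j})$ for all $j$. Theorem \ref{thm:main} shows that $\pi_{v}\cong\pi^{\prime}_{v}$ for all $v\in\Sigma^{\prime}$. As $\Sigma^{\prime}$ contains almost all places, $\pi\cong\pi^{\prime}$ by \cite{JS}.
\end{proof}

\begin{example}
Suppose $n=2$ and $F$ is a cubic field with a complex place. Galois representations have not been attached to the regular algebraic cusp forms over $F$ in general. Theorem \ref{thm:GLn} shows that the newforms of a given level are nevertheless distinguished by a bounded number of Hecke eigenvalues. By Theorem \ref{thm:main}, a bounded number of eigenvalues also suffices to verify a congruence between two of them, at all places prime to $\mathfrak{n}p$, modulo any power of a prime above $p$.
\end{example}

For other groups, the Hecke eigensystem need not determine the automorphic representation. Theorem \ref{thm:main} then says that finitely many places determine the near equivalence class.

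\begin{example}
Suppose $G=GSp_{2g}$ over $\Q$. Siegel cusp forms of weight $k_{1}\geq\dots\geq k_{g}\geq g+1$ are cohomological. Hence, for each degree and level, there is a finite list of Hecke operators whose eigenvalues determine the eigensystem of every such eigenform away from the level. (One applies Theorem \ref{thm:main} for two different primes $p$, so that no unramified prime is omitted.) In the same way, the theorem applies to algebraic modular forms on the exceptional groups that are compact at infinity.
\end{example}

\section{Applications and Conjectures}\label{sec:applications}

Equality of two eigensystems is only one of the relations to which Theorem \ref{thm:abstract} applies. Our first application shows that a functorial transfer can be recognized at finitely many places, uniformly in the weights.

\begin{proposition}\label{prop:functoriality}
Let $(G^{\prime},K^{\prime p})$ be a second group and tame level, with the same set $\Sigma$ and with local Hecke algebras $\HH^{\prime}_{v}$. For each $v\in\Sigma$, let $\xi_{v}:E\otimes\HH_{v}\to E\otimes\HH^{\prime}_{v}$ be a homomorphism of $E$-algebras. Then there is a finite set $S\subseteq\Sigma$ with the following property. If $\lambda\in\XX(K^{p})$ and $\lambda^{\prime}\in\XX(K^{\prime p})$ satisfy $\lambda=\lambda^{\prime}\circ\xi_{v}$ on $\HH_{v}$ for all $v\in S$, then they do so for all $v\in\Sigma$.
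\end{proposition}
\begin{proof}
For each $v\in\Sigma$ and $t\in\HH_{v}$, multiply $t\otimes1-1\otimes\xi_{v}(t)$ by a power of $p$ so that it lies in $\OO\otimes\HH\otimes\HH^{\prime}$. Apply Theorem \ref{thm:abstract} to the set of these elements and to the completed homology of the two groups.
\end{proof}

The field $E$ can be chosen to contain the square roots of all the residue cardinalities of $F$, since $\Q_{p}$ has only finitely many quadratic extensions. So the proposition applies to the maps obtained through the Satake isomorphism from any algebraic homomorphism of finite Galois forms of $L$-groups that is unramified on $\Sigma$.

There is a similar criterion for a Galois representation to be attached to an eigensystem. Let $\Gamma$ be the Galois group of the maximal extension of $F$ that is unramified on $\Sigma$.

\begin{proposition}\label{prop:reciprocity}
Fix a continuous $n$-dimensional representation $\overline{\rho}$ of $\Gamma$ over the residue field of $\OO$. For each $v\in\Sigma$, let $P_{v}\in(\OO\otimes\HH_{v})[x]$ be monic of degree $n$. Then there is a finite set $S\subseteq\Sigma$ with the following property. Suppose $\lambda\in\XX(K^{p})$, and suppose $\rho:\Gamma\to GL_{n}(\OO_{L})$ is a continuous representation over a finite extension $L\subseteq\overline{\Q}_{p}$ of $E$, whose reduction has the same semisimplification as $\overline{\rho}$. If
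\[
\det\left(x-\rho(\textnormal{Frob}_{v})\right)=\lambda(P_{v})
\]
for all $v\in S$, then this holds for all $v\in\Sigma$.
\end{proposition}
\begin{proof}
The determinant attached to $\overline{\rho}$ has a universal deformation ring $B$, which is a complete Noetherian local $\OO$-algebra \cite[\S3.1]{Chenevier}. It is a quotient of $\OO[[y_{1},\dots,y_{d}]]=\Lambda(\Z_{p}^{d})$ for some $d$, so $(\Z_{p}^{d},B,B)$ is a Hecke module. The representation $\rho$ defines a continuous homomorphism $B\to\OO_{\CC_{p}}$. This is an eigensystem, for which $\varphi$ can be taken to be the homomorphism itself. Let $Q_{v}\in B[x]$ be the universal characteristic polynomial of $\textnormal{Frob}_{v}$. Now apply Theorem \ref{thm:abstract} to $M$ and $B$, taking for $\FF$ the coefficients of the polynomials $P_{v}\otimes1-1\otimes Q_{v}$.
\end{proof}

Next, we turn to fields of rationality.

\begin{corollary}\label{cor:fields}
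Let $t_{1},\dots,t_{m}$ be as in Theorem \ref{thm:main}, with $\Sigma^{\prime}=\Sigma$. Then
\[
\Q(\lambda)=\Q(\lambda(t_{1}),\dots,\lambda(t_{m}))
\]
for every classical eigensystem $\lambda$.
\end{corollary}
\begin{proof}
Suppose $\sigma\in\Gal(\overline{\Q}/\Q)$ fixes each $\lambda(t_{j})$. The eigensystems $\sigma\circ\lambda$ and $\lambda$ are both classical and agree on the $t_{j}$, so they are equal.
\end{proof}

Shin and Templier \cite{ShinTemplier} proved finiteness theorems for automorphic representations of general linear and classical groups whose fields of rationality have bounded degree. The following statement allows unbounded ramification only at $p$, but it holds for every group and only involves the unramified Hecke eigenvalues.

\begin{corollary}
Fix $W$ and $d\geq1$. There are only finitely many classical eigensystems $\lambda$ of tame level $K^{p}$ and weight $W$, with arbitrary level at $p$, such that $[\Q(\lambda):\Q]\leq d$.
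\end{corollary}
\begin{proof}
By Lemma \ref{lem:finite_type}, we may replace $C(W)$ by a bounded complex of finite free $\Q[K_{p}]$-modules, on which each $t_{j}$ is represented by matrices over $\Q[K_{p}]$. Let $c$ be a common denominator for the coefficients of their entries, and let $b$ be the sum of the archimedean absolute values of these coefficients. For an open subgroup $I\subseteq K_{p}$, the complex computing $H_{\star}(Y(I),W)$ is a sum of copies of $\Q[K_{p}/I]$. In the basis of cosets, $ct_{j}$ acts by integer matrices with $\ell^{1}$ operator norm at most $cb$. Hence $c\lambda(t_{j})$ is an algebraic integer all of whose conjugates have absolute value at most $cb$, whatever $I$ may be. Only finitely many such algebraic integers have degree at most $d$. By Theorem \ref{thm:main}, the values $\lambda(t_{j})$ determine $\lambda$.
\end{proof}

Finally, we compare our results with the conjecture of \cite{EmertonICM}. Let $\T$ be the closure of the image of $\OO\otimes\HH$ in $\textnormal{End}_{\Lambda}(M)$. The conjecture implies that $\T$ is Noetherian. The argument for (\ref{eq:finite_sum}) shows that every ideal $\mathfrak{a}$ of $\T$ contains a finitely generated ideal $\mathfrak{a}_{0}$ with $\mathfrak{a}M=\mathfrak{a}_{0}M$. Consequently, the subsets of $\XX(K^{p})$ defined by ideals satisfy the descending chain condition. If $M$ is faithfully flat over $\T$, then $\mathfrak{a}=\mathfrak{a}_{0}$ and $\T$ is Noetherian.

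\begin{remark}
Finite generation of $M$ cannot by itself imply that $\T$ is Noetherian. For example, let $M=\Lambda(\Z_{p}^{2})=\OO[[x,y]]$, with the action of the closed subalgebra $\OO+x\OO[[x,y]]$. The ideal $\mathfrak{a}=x\OO[[x,y]]$ of this subalgebra is not finitely generated, since $\mathfrak{a}/\mathfrak{a}^{2}\cong\OO[[y]]$ is not finitely generated over $\OO$. So a proof of Emerton's conjecture will need further arithmetic input. Likewise, our argument gives no bound for the norms of the places in $S$, and we do not know how to obtain one.
\end{remark}

\end{document}
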